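\documentclass[11pt,a4paper]{amsart}
\usepackage[hmargin=3cm,vmargin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{conj}[prop]{Conjecture}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[prop]{Remark}
\newtheorem{example}[prop]{Example}
\numberwithin{equation}{section}
\newcommand{\NN}{\mathbf{N}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\Zh}{\widehat{\mathbf{Z}}}
\newcommand{\QH}{\widetilde{\mathrm{QH}}}
\newcommand{\inv}{^{-1}}
\newcommand{\bd}{\partial}
\newcommand{\cat}{{\rm CAT(0)}\ }
\DeclareMathOperator{\Isom}{Is}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
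\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}

\begin{document}
\title[Automatic continuity in rank one]{Automatic continuity of rank one actions and of quasi-morphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every abstract action of a locally compact group on a proper \cat space which contains two independent
rank one isometries is continuous on its limit set, with one exception: actions through the M\"obius group of the
$2$-sphere. We also prove that an abstract homomorphism from any locally compact group onto a dense subgroup of a
non-compact adjoint simple Lie group with a compact Cartan subgroup is continuous. Finally, the coboundary of every
homogeneous quasi-morphism of a locally compact group is continuous. No measurability or countability assumption is
made. The three results share one source, the Galois invariance of the counting formulas of Frobenius.
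\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a locally compact group. A homomorphism or an action of $G$ is called \textbf{abstract} when it is not
assumed to be continuous, or even measurable. In their study of rank one isometries, P.-E.~Caprace and K.~Fujiwara
\cite{CF} proved a trichotomy for groups acting on proper \cat spaces, stated in terms of closed isometry groups and
continuous quasi-morphisms. They also showed that a homogeneous quasi-morphism of $G$ with \emph{integer} values is
always continuous. The purpose of this paper is to determine how much continuity is automatic, both for the actions and
for arbitrary real-valued quasi-morphisms.

Let $X$ be a proper \cat space. A hyperbolic isometry of $X$ has \textbf{rank one} if none of its axes bounds a flat
half-plane. Two such isometries are \textbf{independent} if they have no common fixed point in $\bd X$. If
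$\Gamma<\Isom(X)$ contains two independent rank one isometries, then the pointwise stabilizer in $\overline\Gamma$ of
the limit set $\Lambda$ is compact. We call the quotient of $\overline\Gamma$ by this subgroup the \textbf{boundary
group} of $\Gamma$.

\begin{thm}\label{thm:main}
Let $G$ be a locally compact group, $X$ be a proper \cat space and $\rho:G\to\Isom(X)$ be an abstract homomorphism whose
image contains two independent rank one isometries. Let $M$ be the boundary group of $\rho(G)$. Then at least one of
the following assertions holds:
\begin{enumerate}
\item The induced homomorphism $G\to M$ is continuous. In particular $G$ acts continuously on the limit set, and compact
subsets of $G$ have bounded orbits in $X$.
\item $M$ is isomorphic to $\PSL_2(\CC)$ or to $\Isom(\HH^3)$.
\end{enumerate}
\end{thm}

\begin{remark}\
\begin{enumerate}
\item[(a)] The exception is real. A field embedding $\QQ_p\to\CC$ gives an action of the compact group $\SL_2(\ZZ_p)$
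on $\HH^3$ which extends the usual action of $\SL_2(\ZZ)$. The theorem says that nothing of this kind can happen on
$\HH^2$, on a locally finite building, or on any other proper \cat space, unless it comes from $\HH^3$.
\item[(b)] If $G$ preserves no proper non-empty closed convex subset of $X$, then $M=\overline{\rho(G)}$, and (1) means
that $\rho$ itself is continuous.
\item[(c)] When $M$ is totally disconnected, the proof is a divisibility argument in the tradition of R.~Dudley
\cite{Dudley} and R.~Alperin \cite{Alperin}. That argument is of no use when translation lengths vary continuously. The
substance of the theorem is the case where $M$ is a Lie group.
\end{enumerate}
\end{remark}

For Lie groups our method is not confined to rank one.

\begin{thm}\label{thm:Lie}
Let $S$ be a connected non-compact simple Lie group with trivial centre. Assume that $S$ has a compact Cartan subgroup,
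or that $S=\SO(n,1)^\circ$ with $n\geq 5$ odd. Let $G$ be a locally compact group and $\rho:G\to\Aut(S)$ be an abstract
homomorphism such that $\overline{\rho(G)}$ contains $S$. Then $\rho$ is continuous.
\end{thm}

The hypothesis on $S$ holds for all groups of real rank one other than $\PSL_2(\CC)$, for all groups of Hermitian type,
and for all non-compact real forms of the types $B_n$, $C_n$, $G_2$, $F_4$, $E_7$ and $E_8$.

Results of this kind go back to B.~L.~van der Waerden \cite{vdW}. A.~Borel and J.~Tits \cite{BT} treated the case where
$G$ is an isotropic simple algebraic group, and L.~Kramer \cite{Kramer} the case where $G$ is $\sigma$-compact and
$\rho$ is an isomorphism onto $S$; see also \cite{BHK}. In Theorem~\ref{thm:Lie} the source is arbitrary, the kernel
may be dense, and the image need not contain any unipotent element. The essential case is the following.

\begin{cor}\label{cor:compact}
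Let $S$ be as in Theorem~\ref{thm:Lie}. Then no dense subgroup of $S$ is an abstract quotient of a compact group. In
particular, none is a quotient of an ultraproduct of finite groups.\qed
\end{cor}

B.~Zilber \cite{Zilber} asked whether a \emph{compact} simple Lie group can be a quotient of an ultraproduct of finite
groups. N.~Nikolov, J.~Schneider and A.~Thom \cite{NST} showed that it cannot. Their proof uses the classification of
finite simple groups and a bi-invariant metric on the target. Neither is used here.

We do not obtain the statement which we believe to be the final one.

\begin{conj}\label{conj}
Theorem~\ref{thm:Lie} holds for every connected non-compact simple Lie group with trivial centre which is not a complex
Lie group.
\end{conj}

The cases left open are, up to local isomorphism, the groups $\SL_n$ over the reals or the quaternions with $n\geq3$,
the groups $\SO(p,q)$ with $p,q\geq3$ both odd, and two real forms of $E_6$.

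\medskip
We now turn to quasi-morphisms. The \textbf{coboundary} of a map $\varphi:G\to\RR$ is the function
$$d\varphi(g,h)=\varphi(gh)-\varphi(g)-\varphi(h).$$
The map $\varphi$ is a \textbf{quasi-morphism} if $d\varphi$ is bounded, and it is \textbf{homogeneous} if
$\varphi(g^n)=n\varphi(g)$ for all $g\in G$ and $n\in\ZZ$. A homogeneous quasi-morphism of a locally compact group is
known to be continuous if it is Borel \cite[Lemma~7.4]{BIW}, if it takes integer values \cite[Theorem~A.1]{CF}, or if the
group is a semisimple Lie group \cite{Shtern}. In general it need not be continuous, even after subtracting a
homomorphism (Example~\ref{ex:central}). The correct statement concerns the coboundary.

\begin{thm}\label{thm:qm}
Let $G$ be a locally compact group and $\varphi:G\to\RR$ be any homogeneous quasi-morphism. Then
$d\varphi:G\times G\to\RR$ is continuous.
\end{thm}

Thus every class in the kernel of the map $H^2_{\mathrm b}(G,\RR)\to H^2(G,\RR)$, where $G$ is viewed as a discrete
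group, comes from continuous bounded cohomology. The theorem fails for Polish groups (Example~\ref{ex:Polish}).

\begin{cor}\label{cor:qm}
Let $G$ be a locally compact group.
\begin{enumerate}
\item[(i)] If $G$ is amenable as a topological group, then every homogeneous quasi-morphism of $G$ is a homomorphism.
Hence the stable commutator length vanishes on $[G,G]$.
\item[(ii)] If $G$ is a closed chamber-transitive group of type-preserving automorphisms of a locally finite building of
finite rank, then every homogeneous quasi-morphism of $G$ is the sum of a continuous one and of a homomorphism.
\end{enumerate}
\end{cor}

The groups in (i) are usually far from amenable as abstract groups. For profinite groups, (i) can also be deduced from the
theorem of N.~Nikolov and D.~Segal on commutator width \cite{NS}. Part (ii) applies to the geometric completions of
Kac--Moody groups over finite fields.

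Quasi-morphisms give in turn a version of Theorem~\ref{thm:main} for spaces which need not be proper. The hypothesis is
the one under which M.~Bestvina and K.~Fujiwara \cite{BF} construct quasi-morphisms. It is recalled in
Section~\ref{sec:hyp}.

\begin{thm}\label{thm:hyp}
Let a locally compact group $G$ act abstractly by isometries on a Gromov hyperbolic geodesic space. If $G$ contains two
independent loxodromic elements which are not $G$-equivalent, then some open subgroup of $G$ has bounded orbits.
\end{thm}

Homomorphisms to acylindrically hyperbolic groups were studied by O.~Bogopolski and S.~Corson \cite{BC}.
Theorem~\ref{thm:hyp} assumes no form of discreteness.

All these statements take the existence of rank one or loxodromic elements as a hypothesis, and we contribute nothing to
the existence problem. For geometric actions on proper \cat spaces, that problem is treated in the recent work of
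N.~Cavallucci, A.~Lytchak and S.~Stadler \cite{CLS1,CLS2}.

\medskip
The idea behind the proofs is as follows. If $xyz=1$ in a profinite group, then for every unit $\lambda$ of the ring
$\Zh$ of profinite integers, some conjugates of $x^\lambda$, $y^\lambda$ and $z^\lambda$ also have product $1$. This is a
classical consequence of character theory. We show that the units of $\Zh$ are equidistributed, in a weak sense, under
\emph{discontinuous} homomorphisms to tori. One can therefore choose $\lambda$ so as to prescribe approximately the
rotation parts of the three isometries. Non-positive curvature forbids certain triples of rotations, and this yields a
contradiction.

The paper is organized as follows. Section~\ref{sec:prel} contains the facts on profinite and locally compact groups.
Theorem~\ref{thm:Lie} is proved in Section~\ref{sec:Lie} and Theorem~\ref{thm:main} in Section~\ref{sec:cat}.
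Section~\ref{sec:qm} deals with quasi-morphisms and hyperbolic spaces, and depends only on Section~\ref{sec:prel}. The
appendix contains the two examples.

\bigskip\noindent\textbf{Convention.} Topological groups are Hausdorff. For a Lie group $S$, we denote by $\Aut(S)$ the
group of its continuous automorphisms. A subgroup $H<G$ is \textbf{commensurated} if $H\cap gHg\inv$ has finite index in
$H$ for every $g\in G$. We write $\QH(G)$ for the space of homogeneous quasi-morphisms of the abstract group $G$ modulo
homomorphisms.

\section{Profinite powers and locally compact groups}\label{sec:prel}

\subsection{Powers of conjugacy classes}

Let $\Zh=\prod_p\ZZ_p$ and let $\Zh^\times$ be its group of units. For an element $x$ of a profinite group, the map
$n\mapsto x^n$ extends to a continuous homomorphism $\nu\mapsto x^\nu$ defined on $\Zh$.

The next statement is classical. Part (i) is the rationality argument used in inverse Galois theory, see
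\cite[Chapter~7]{Serre}, and part (ii) is due to K.~Honda \cite{Honda}.

\begin{prop}\label{prop:Galois}
Let $K$ be a profinite group and $\lambda\in\Zh^\times$.
\begin{enumerate}
\item[(i)] If $x,y,z\in K$ satisfy $xyz=1$, then some conjugates of $x^\lambda,y^\lambda,z^\lambda$ have product $1$.
\item[(ii)] If $g\in K$ is a commutator, then so is $g^\lambda$.
\end{enumerate}
\end{prop}

\begin{proof}
By compactness we may assume that $K$ is finite. By the formulas of Frobenius, the number of triples of conjugates of
$x,y,z$ with product $1$ and the number of pairs with commutator $g$ are positive rational multiples of
$$\sum_\chi\frac{\chi(x)\chi(y)\chi(z)}{\chi(1)}\qquad\text{and}\qquad\sum_\chi\frac{\chi(g)}{\chi(1)}$$
respectively, where $\chi$ runs over the irreducible characters of $K$. The automorphism of the cyclotomic field which
raises roots of unity to the power $\lambda$ maps $\chi(k)$ to $\chi(k^\lambda)$. Hence these sums remain non-zero when
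the group elements are replaced by their $\lambda$-th powers.
\end{proof}

To use this proposition we need to know that $\Zh^\times$ is large as a subset of the \emph{abstract} group $\Zh$.

\begin{lem}\label{lem:units}
Let $E$ be a compact torus and $\Omega\subset E$ be a non-empty open subset. There is a dense open subset $E_0\subset E$
with the following property: for every abstract homomorphism $r:\Zh\to E$ with $r(1)\in E_0$, there exists
$\lambda\in\Zh^\times$ such that $r(\lambda)\in\Omega$.
\end{lem}

\begin{proof}
Fix an invariant metric on $E$ and $\varepsilon>0$ such that $\Omega$ contains an open ball of radius $2\varepsilon$.
Cover $E$ by open balls $B_1,\dots,B_N$ of radius $\varepsilon$. Let $E_0$ be the set of $t\in E$ such that for each $j$
there is an integer $n_j\in N!\,\ZZ$ with $t^{n_j}\in B_j$. This set is open. If $t$ generates a dense subgroup of $E$,
then so does $t^{N!}$, and thus $t\in E_0$. Hence $E_0$ is dense.

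Suppose that $t=r(1)$ lies in $E_0$ and choose $n_1,\dots,n_N$ accordingly. For every prime $p$ the integers
$-n_1,\dots,-n_N$ miss some residue class modulo $p$. Indeed, they are all divisible by $p$ if $p\leq N$, and there are
fewer than $p$ of them otherwise. Therefore there is $u\in\Zh$ such that $u+n_1,\dots,u+n_N$ are all units. Every
point of $E$ is at distance less than $2\varepsilon$ from some $t^{n_j}$. The same is then true of the translates
$r(u+n_j)=r(u)t^{n_j}$, so one of them lies in $\Omega$.
\end{proof}

\subsection{The local structure of locally compact groups}

We use the solution of Hilbert's fifth problem in the following form.

\begin{prop}\label{prop:local}
Let $G$ be a locally compact group. There exist a connected simply connected Lie group $L$, a compact group $K$ and a
continuous open homomorphism $\pi:L\times K\to G$. The image $O$ of $\pi$ is an open commensurated subgroup of $G$.
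\end{prop}

\begin{proof}
The first assertion is Iwasawa's local splitting theorem, see \cite{HMsplit}. The open subgroup $O$ contains $G^\circ$,
which contains $\pi(L)$. Thus $O/G^\circ$ is compact and open in $G/G^\circ$, and any two compact open subgroups are
commensurable.
\end{proof}

The notation $L$, $K$, $\pi$, $O$ is kept throughout the paper. The following criterion is standard.

\begin{lem}\label{lem:bounded}
Let $M$ be a locally compact group without non-trivial compact normal subgroups, and let $\rho:G\to M$ be an abstract
homomorphism with dense image. If $\rho(O)$ is relatively compact, then $\rho$ is continuous.
\end{lem}

\begin{proof}
Consider the compact sets $\overline{\rho(U)}$, where $U\subset O$ runs over the identity neighbourhoods. Their
intersection is a compact subgroup normalized by $\rho(G)$, hence by $M$, and is therefore trivial. By compactness,
every identity neighbourhood of $M$ contains one of these sets.
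\end{proof}

We shall also use that \emph{every abstract homomorphism from a compact group to $\ZZ$ is trivial}, see
\cite[Corollary~3]{Alperin} or \cite[Theorem~A.1]{CF}.

\section{Homomorphisms to simple Lie groups}\label{sec:Lie}

In this section $S$ is as in Theorem~\ref{thm:Lie} and $\mathfrak s$ is its Lie algebra. Note that $\mathfrak s$ is
absolutely simple. The group $\Aut(S)$ acts by isometries on the symmetric space of $S$ and contains $S$ as an open
subgroup of finite index. A closed subgroup of $\Aut(S)$ normalized by $S$ is trivial or contains $S$.

We fix a Cartan subgroup $C=A\times T$ of $S$, with $T$ a compact torus, as follows.
\begin{itemize}
\item If $S$ has a compact Cartan subgroup, then $T$ is such a subgroup and $A$ is trivial.
\item If $S=\SO(n,1)^\circ$ with $n\geq5$ odd, we view $\Aut(S)=\Isom(\HH^n)$ as the M\"obius group of
$\RR^{n-1}\cup\{\infty\}$. Then $A$ is the group of positive homotheties and $T$ is a maximal torus of $\SO(n-1)$.
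\end{itemize}
The $T$-component of an element of $C$ is called its \textbf{rotation part}.

In both cases $C$ is its own centralizer in $\Aut(S)$. In the second case this is immediate. In the first, an
automorphism of $\mathfrak s$ which centralizes $T$ acts on each complex root space by a scalar of modulus one, and so
belongs to $T$. In particular, in the first case $T$ contains the geodesic symmetry at its fixed point in the symmetric
space.

We call $c\in C$ \textbf{strongly regular} if its centralizer in $\Aut(S)$ equals $C$. Such elements form a dense open
subset of $C$, because $C$ is connected and has finite index in its normalizer. Every element of $S$ sufficiently close
to a strongly regular $c\in C$ is conjugate to an element of $C$ close to $c$.

\subsection{Forbidden triples of rotations}

We say that a triple $(c_1,c_2,c_3)\in C^3$ is \textbf{realizable} if some $\Aut(S)$-conjugates of $c_1,c_2,c_3$ have
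product $1$.

\begin{prop}\label{prop:forbidden}
There is a non-empty open subset $\Omega\subset T^3$ such that no triple in $C^3$ with rotation parts in $\Omega$ is
realizable.
\end{prop}

\begin{proof}
Assume first that $C=T$. Fix an angle $\theta\in(2\pi/3,\pi)$. Let $U\subset T$ be the set of elements whose
differential at the fixed point of $T$ turns every non-zero tangent vector by an angle greater than $\theta$. This set is
open and contains the geodesic symmetry. We put $\Omega=U^3$.

Suppose that $x,y,z$ are conjugates of elements of $U$ with $xyz=1$, and let $a,b,c$ be their respective fixed points.
Since $xy$ fixes $c$, we have $y.c=x\inv.c$. Call this point $c'$ and let $m$ be the midpoint of $[c,c']$. We have
$d(b,c)=d(b,c')$, and the angle at $b$ between $c$ and $c'$ exceeds $\theta$ unless $b=c$. By comparison,
$d(c,c')\geq 2d(b,c)\sin(\theta/2)$ and
$$d(b,m)^2\leq d(b,c)^2-\tfrac14d(c,c')^2\leq\kappa^2d(b,c)^2,\qquad\text{where }\kappa=\cos(\theta/2)<\tfrac12 .$$
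In the same way $d(a,m)\leq\kappa\, d(a,c)$. Therefore
$$d(a,b)\leq\kappa\big(d(a,c)+d(b,c)\big).$$
The relations $yzx=zxy=1$ give the two cyclically permuted inequalities. Adding all three, we find that the perimeter $P$
of the triangle $abc$ satisfies $P\leq2\kappa P$. Hence $a=b=c$. At this point the orthogonal maps $-dx$, $-dy$, $-dz$
have product $-1$, although each turns every vector by less than $\pi/3$. This is absurd.

\smallskip
Assume now that $S=\SO(n,1)^\circ$ with $n\geq5$ odd. Then $-1\in T$. Let $\Omega$ be the set of $(t_1,t_2,t_3)\in T^3$
such that $\|t_1-1\|$, $\|t_2-1\|$ and $\|t_3+1\|$ are all less than $1/2$ in the operator norm. Suppose that $xyz=1$,
where $x,y,z$ are conjugate to elements $c_1,c_2,c_3$ of $C$ with these rotation parts. We may assume that $x=c_1$. The
element $xy=z\inv$ has two fixed points at which the orthogonal part of its derivative is conjugate to $t_3\inv$. One of
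them, say $p$, is different from $\infty$. Then $y.p=x\inv.p\neq\infty$. Let $Q$ be the orthogonal part of the derivative
of $y$ at $p$. By the chain rule,
\begin{equation}\label{eq:Q}
\|t_1Q+1\|<1/2 .
\end{equation}

We claim that $Q$ is within distance $\|t_2-1\|$ of a product of two reflections, which may be equal. Write
$y=\gamma c_2\gamma\inv$. If $\gamma$ is a similarity, then $Q$ is conjugate to $t_2$ and the claim is clear. Otherwise
$\gamma=\sigma\iota\sigma'$, where $\sigma,\sigma'$ are similarities and $\iota$ is the inversion in the unit sphere.
The orthogonal part of the derivative of $\iota$ at any point of $\RR^{n-1}\setminus\{0\}$ is a reflection. Hence, if
$\gamma\inv.p\neq\infty$, then $Q$ is conjugate to $R\,t'R'$, where $R,R'$ are reflections and $t'$ is an orthogonal
conjugate of $t_2$. The claim follows in this case, and by continuity in $p$ in the remaining one.

Since $n-1>2$, a product of two reflections fixes some unit vector $v$. By the claim, $|t_1Qv-v|<1$. But \eqref{eq:Q}
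gives $|t_1Qv-v|>3/2$, a contradiction.
\end{proof}

The inequality $n-1>2$ is what fails for $\HH^3$.

\begin{lem}\label{lem:open}
The set of realizable triples has non-empty interior in $C^3$.
\end{lem}

\begin{proof}
Choose $c_1,c_2\in C$ such that $c_1$, $c_2$ and $(c_1c_2)\inv$ are strongly regular. The pairs in $S\times S$ which fix
no common non-zero vector of $\mathfrak s$ form a non-empty Zariski open subset, hence a dense one. Choose such a pair
$(x,y)$ close to $(c_1,c_2)$ and put $z=(xy)\inv$. Each of $x,y,z$ is conjugate into $C$. Consider the map
$$S^3\to S,\qquad(g_1,g_2,g_3)\mapsto g_1xg_1\inv\cdot g_2yg_2\inv\cdot g_3zg_3\inv.$$
The image of its differential at $(1,1,1)$ contains $(1-\Ad x)\mathfrak s+\Ad x\,(1-\Ad y)\mathfrak s$. A vector
orthogonal to this subspace for the Killing form is fixed by $x$ and $y$, hence is zero. Thus the map is a submersion at
$(1,1,1)$. By the implicit function theorem, it still takes the value $1$ after any small perturbation of $x$, $y$ and $z$.
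\end{proof}

\subsection{Compact sources}

\begin{prop}\label{prop:profinite}
Let $K$ be a profinite group and $\rho:K\to\Aut(S)$ be an abstract homomorphism. Then $\overline{\rho(K)}$ does not
contain $S$.
\end{prop}

\begin{proof}
Let $\Omega\subset E=T^3$ be given by Proposition~\ref{prop:forbidden} and let $E_0$ be given by Lemma~\ref{lem:units}.
Call a triple in $C^3$ \emph{good} if its entries are strongly regular and its triple of rotation parts lies in $E_0$.
Good triples form a dense open subset of $C^3$. By Lemma~\ref{lem:open}, some good triple is realizable. Hence the pairs
$(g,h)\in S\times S$ for which $g$, $h$ and $(gh)\inv$ are conjugate to the entries of a good triple form a non-empty
open set.

Suppose that $\overline{\rho(K)}$ contains $S$. Then there are $x_1,x_2,x_3\in K$ with $x_1x_2x_3=1$ and
$g_1,g_2,g_3\in\Aut(S)$ such that the elements $c_i=g_i\rho(x_i)g_i\inv$ form a good triple. For each $\nu\in\Zh$ the
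element $c_i(\nu)=g_i\rho(x_i^\nu)g_i\inv$ commutes with $c_i$, and so lies in $C$. Taking the rotation parts of
$c_1(\nu),c_2(\nu),c_3(\nu)$ defines an abstract homomorphism $r:\Zh\to E$ with $r(1)\in E_0$. By Lemma~\ref{lem:units}
there is a unit $\lambda$ with $r(\lambda)\in\Omega$. By Proposition~\ref{prop:Galois}(i), the triple
$(c_1(\lambda),c_2(\lambda),c_3(\lambda))$ is realizable. This contradicts the choice of $\Omega$.
\end{proof}

We record a remark which will be used several times. Let $\rho:H\to\Aut(S)$ be a homomorphism such that
$\overline{\rho(H)}\supset S$. For each normal subgroup $N$ of $H$, either $\rho(N)$ is trivial or
$\overline{\rho(N)}\supset S$. Consequently:
\begin{equation}\label{eq:normal}
\parbox{0.85\textwidth}{\emph{$\rho$ kills every soluble normal subgroup of $H$, and at least one of any two commuting
normal subgroups.}}
\end{equation}

\begin{prop}\label{prop:connected}
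Let $K$ be a compact connected group and $\rho:K\to\Aut(S)$ be an abstract homomorphism. Then $\overline{\rho(K)}$ does
not contain $S$.
\end{prop}

\begin{proof}
Suppose the contrary. The group $K$ is a quotient of the product of an abelian group and of a possibly infinite product
$\prod_iK_i$ of simply connected compact simple Lie groups \cite[Theorem~9.24]{HM}. By \eqref{eq:normal} we may assume
that $K=\prod_iK_i$. Let $D=\prod_iD_i$ be a product of maximal tori. Every element of $K$ is conjugate into $D$.

If $C$ is compact, then by density $\rho(D)$ contains a conjugate of a strongly regular element of $C$. Being abelian,
$\rho(D)$ is contained in a conjugate of $C$. Hence all elements of $\rho(K)$ have eigenvalues of modulus one on
$\mathfrak s$. The same then holds for all elements of $S$, which is absurd since $S$ is not compact.

Assume now that $S=\SO(n,1)^\circ$ with $n\geq5$. By \eqref{eq:normal} we may assume either that all $K_i$ have rank at
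least $2$, or that all are equal to $\SU(2)$.

In the first case, $\rho(D)$ contains a loxodromic isometry of $\HH^n$. The group $D$ acts by translations on its axis,
which gives a non-zero homomorphism $\ell:D\to\RR$. The normalizer of $D$ preserves this axis. Hence
$\ell(wtw\inv t\inv)=0$ for all $t\in D$ whenever $w$ is the square of an element of the normalizer.

The Weyl group $W_i$ of $K_i$ contains three squares without a common non-zero fixed vector in the Lie algebra of $D_i$.
Indeed, a Coxeter element does not have the eigenvalue $1$, and has the eigenvalue $-1$ with multiplicity at most $2$.
Thus its square fixes a subspace of dimension at most $2$. The subspace fixed by all squares is $W_i$-invariant, hence
zero because $W_i$ is irreducible and non-abelian. So two more squares suffice. Choosing them in every factor, we obtain
squares $w_1,w_2,w_3$ in the normalizer of $D$ for which the homomorphism
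$$D^3\to D,\qquad(t_1,t_2,t_3)\mapsto\prod_{j}w_jt_jw_j\inv t_j\inv$$
is onto. Therefore $\ell=0$, a contradiction.

In the second case $\rho$ kills the centre, and so factors through a product of copies of $\SO(3)$. Any two rotations of
$\RR^3$ can be written as $s_0s_1$ and $s_0s_2$, where $s_0,s_1,s_2$ are half-turns: take the axis of $s_0$ orthogonal to
the axes of both. Hence $\rho(K)\times\rho(K)$ is contained in the set of pairs $(s_0s_1,s_0s_2)$ with
$s_j\in\Isom(\HH^n)$ and $s_j^2=1$. A conjugacy class of such elements $s_j$ has dimension $k(n+1-k)$ for some $k$.
Our set of pairs is therefore semi-algebraic of dimension at most $\frac34(n+1)^2$. For $n>3$ this is less than
$n(n+1)=\dim(S\times S)$, which contradicts density.
\end{proof}

\subsection{Arbitrary sources}

\begin{proof}[Proof of Theorem~\ref{thm:Lie}]
Let $\pi:L\times K\to O<G$ be as in Proposition~\ref{prop:local} and put $\rho'=\rho\circ\pi$. The identity component of
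$\overline{\rho(O)}$ does not change when $O$ is replaced by a subgroup of finite index. Since $O$ is commensurated, this
component is normalized by $\rho(G)$. It is therefore trivial or equal to $S$.

Suppose that it is trivial, so that $\rho(O)$ is discrete. A discrete abelian subgroup of $\Aut(S)$ is finitely generated,
since its Zariski closure is an abelian Lie group with finitely many components. The one-parameter subgroups of $L$ are
divisible and generate $L$, so $\rho'(L)=1$. Every element of $K$ lies in a compact abelian subgroup, which has no
non-trivial homomorphism to $\ZZ$ and hence has finite image. Thus $\rho(O)$ is a linear torsion group. By the
Jordan--Schur theorem it has an abelian subgroup of finite index, and so it is finite. Lemma~\ref{lem:bounded}, applied
with $M=\overline{\rho(G)}$, shows that $\rho$ is continuous.

Suppose now that $\overline{\rho(O)}\supset S$. Proposition~\ref{prop:connected} shows that $\rho'$ kills the normal
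subgroup $K^\circ$. Proposition~\ref{prop:profinite}, applied to $K/K^\circ$, then shows that it kills $K$. By
\eqref{eq:normal}, the restriction of $\rho'$ to $L$ factors through a quotient $H$ of $L$ which is a simple Lie group
with trivial centre. By Proposition~\ref{prop:connected} the group $H$ is not compact. Thus $H=\mathbf H(k)^+$, where
$k$ is $\RR$ or $\CC$ and $\mathbf H$ is an isotropic absolutely simple $k$-group.

Since $H$ is simple, its image lies in $S$. It is Zariski dense in the absolutely simple adjoint $\RR$-group underlying
$S$. By the Borel--Tits theorem \cite[Th\'eor\`eme~(A)]{BT}, such a homomorphism is induced by a field homomorphism
$k\to\RR$ followed by an isogeny. The only possibility is that $k=\RR$ and that the field homomorphism is the identity.
Hence $\rho'$ is continuous. As $\pi$ is open, so is $\rho$.
\end{proof}

\section{Proper \cat spaces with rank one isometries}\label{sec:cat}

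Let $X$ be a proper \cat space with a base point $o$. In this section a subgroup of $\Isom(X)$ is called
\textbf{non-elementary} if it contains two independent rank one isometries. We use the following known facts.

\begin{enumerate}
\item[(F1)] A rank one isometry $g$ acts on $\bd X$ with north-south dynamics. Its attracting point $g^+$ is joined to
every other point of $\bd X$ by a line which bounds no flat half-plane \cite[Lemma~III.3.3]{Ballmann}.
\item[(F2)] If $h_n.o$ and $h_n\inv.o$ converge to the two ends of such a line, then $h_n$ has rank one for all large $n$
\cite[Lemma~III.3.2]{Ballmann}.
\item[(F3)] A group which contains a rank one isometry and has no finite orbit in $\bd X$ is non-elementary. The
attracting points of the rank one elements of a non-elementary group are dense in its limit set
\cite[Propositions~3.4 and~3.5]{CF}.
\item[(F4)] A closed non-elementary subgroup of $\Isom(X)$ has an open subgroup of finite index which, modulo a compact
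normal subgroup, is either totally disconnected or a simple Lie group of real rank one \cite{Hamenstadt}.
\end{enumerate}

Let $\Gamma$ be non-elementary with limit set $\Lambda$, and let $W$ be the pointwise stabilizer of $\Lambda$ in
$\overline\Gamma$. The group $W$ preserves the parallel sets of the axes of two independent rank one elements. Large
tubular neighbourhoods of these two sets have a non-empty bounded intersection, so $W$ is compact. Conversely, a normal
subgroup $N$ of $\Gamma$ with bounded orbits is contained in $W$, because $d(n\gamma.o,\gamma.o)$ is bounded
independently of $n\in N$ and $\gamma\in\Gamma$. Applied to $\overline\Gamma$, this shows that the boundary group
$\overline\Gamma/W$ has no non-trivial compact normal subgroup.

\begin{lem}\label{lem:commensurated}
Let $\Gamma$ be non-elementary and let $H<\Gamma$ be a commensurated subgroup with unbounded orbits. Then $H$ is
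non-elementary and has the same limit set as $\Gamma$.
\end{lem}

\begin{proof}
Commensurable groups have the same limit set. Hence the limit set of $H$ is non-empty, closed and $\Gamma$-invariant. By
(F1) and (F3) it equals $\Lambda$.

Since $H$ is not contained in $W$, there are a rank one element $g\in\Gamma$ and $h\in H$ with $h.g^+\neq g^+$. Choose
$h_n\in H$ such that $h_n.o\to g^+$ and such that $h_n\inv.o$ converges to some $\eta\in\bd X$. Replacing $h_n$ by
$h_nh$ if necessary, we may assume that $\eta\neq g^+$. By (F1) and (F2), the group $H$ contains a rank one isometry.
At most two points of $\bd X$ therefore have a finite $H$-orbit. These points form a $\Gamma$-invariant set, which must
be empty. We conclude by (F3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\Gamma=\rho(G)$ and $M=\overline\Gamma/W$, and let $\bar\rho:G\to M$ be the induced homomorphism. By (F4), either
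$M$ is totally disconnected, or $S=M^\circ$ is a simple Lie group of real rank one which has finite index in $M$.

In the latter case, an element of $M$ which centralizes $S$ fixes the attracting point of every rank one element, and
is thus trivial by (F3). Hence $S$ has trivial centre and $M$ is an open subgroup of $\Aut(S)$. If $S=\PSL_2(\CC)$, then
Assertion~(2) holds. Otherwise Theorem~\ref{thm:Lie} applies and gives Assertion~(1).

We assume henceforth that $M$ is totally disconnected. By Lemma~\ref{lem:bounded} it suffices to show that $\rho(O)$ has
bounded orbits. Suppose that it does not. By Lemma~\ref{lem:commensurated}, the group $\rho(O)$ is non-elementary with
limit set $\Lambda$. By the same lemma, each normal subgroup of $\rho(O)$ is either contained in $W$ or non-elementary.
This has two consequences.

First, some element $u$ of $L$ or of $K$ is mapped to a rank one isometry. Second, $\bar\rho(O)$ has no non-trivial
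abelian normal subgroup, so that the restriction of $\bar\rho\circ\pi$ to $L$ factors through a semisimple Lie group with
trivial centre. In such a group every element has a positive power lying on a one-parameter subgroup. If $u\in K$, then $u$ lies
in a compact abelian subgroup. In either case we obtain an abelian group $B$, divisible or compact, and a homomorphism
$B\to M$ whose image contains the class of a rank one isometry $g$.

Let $P$ be the subgroup of $\overline\Gamma$ fixing both ends of an axis of $g$. It contains $W$, and the image of $B$
lies in $P/W$. The parallel set of the axis is a product $\RR\times Y$ with $Y$ compact. The action of $P$ by
translations on the first factor is a continuous proper homomorphism $\beta:P/W\to\RR$ with $\beta(g)\neq0$. Its image is
closed by properness. It is also countable, since $\beta$ kills a compact open subgroup of the second countable group
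$P/W$. Thus it is infinite cyclic. We have obtained a non-trivial homomorphism $B\to\ZZ$, which is impossible.
\end{proof}

\section{Quasi-morphisms of locally compact groups}\label{sec:qm}

We recall some basic facts, see \cite{Bavard} and \cite[Chapter~2]{Calegari}. A homogeneous quasi-morphism $\varphi$ is
invariant under conjugation, and it vanishes if it is bounded. Its restriction to any soluble subgroup is a homomorphism.
Its \textbf{defect} $\Delta=\sup|d\varphi|$ is also the supremum of $|\varphi|$ on the set of commutators.

\begin{lem}\label{lem:normal}
Let $\varphi$ be a homogeneous quasi-morphism of a group $G$, and let $N$ be a normal subgroup on which $\varphi$ is a
homomorphism. For all $n,n'\in N$ and $g,g'\in G$ we have
$$\varphi(ng)=\varphi(n)+\varphi(g)\qquad\text{and}\qquad d\varphi(ng,n'g')=d\varphi(g,g').$$
\end{lem}

\begin{proof}
We have $(ng)^k=n_kg^k$, where $n_k$ is a product of $k$ conjugates of $n$. Hence $\varphi(n_k)=k\varphi(n)$ and
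$k\,|\varphi(ng)-\varphi(n)-\varphi(g)|\leq\Delta$. This proves the first identity. The second follows by applying it to
$ngn'g'=(n\cdot gn'g\inv)gg'$.
\end{proof}

\subsection{Continuity of the coboundary}

\begin{prop}\label{prop:qm:compact}
Every homogeneous quasi-morphism $\varphi$ of a compact group $K$ is a homomorphism.
\end{prop}

\begin{proof}
Assume first that $K$ is profinite, and let $g\in K$ be a commutator. Every even integer $2k$ is a sum of two units of
$\ZZ_p$ for each prime $p$, hence a sum $\lambda+\mu$ of two units of $\Zh$. By Proposition~\ref{prop:Galois}(ii), the
element $g^{2k}=g^\lambda g^\mu$ is a product of two commutators. Hence $|2k\varphi(g)|\leq3\Delta$ for all $k$, so that
$\varphi(g)=0$. Thus $\varphi$ vanishes on commutators, and $\Delta=0$.

In general, every element of $[K^\circ,K^\circ]$ is a commutator by Got\^o's theorem \cite[Theorem~9.2]{HM}. Hence
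$\varphi$ is bounded, and thus zero, on this subgroup. It is therefore a homomorphism on $K^\circ$. By Lee's supplement
theorem \cite[Theorem~9.41]{HM} we have $K=K^\circ P$ for some profinite subgroup $P$. We conclude by
Lemma~\ref{lem:normal} and the first paragraph.
\end{proof}

\begin{prop}\label{prop:qm:local}
Let $G$ be a locally compact group and $O$ be as in Proposition~\ref{prop:local}.
\begin{enumerate}
\item[(i)] For every homogeneous quasi-morphism $\varphi$ of $O$, we have $d\varphi(u,v)\to0$ as $u,v\to1$.
\item[(ii)] The space $\QH(O)$ is finite-dimensional.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\psi=\varphi\circ\pi$ and let $L=R\rtimes H$ be a Levi decomposition. The map $\psi$ is a homomorphism on the
soluble group $R$ and, by Proposition~\ref{prop:qm:compact}, on $K$. By Lemma~\ref{lem:normal}, the value of $d\psi$ on a
pair of elements of $L\times K$ depends only on their components in $H$.

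(i). The Lie algebra of $H$ is spanned by vectors of the form $(1-\Ad h)\xi$. Hence some identity neighbourhood of $H$
consists of products of $\dim H$ commutators, and $\psi$ is bounded there. By homogeneity, $\psi(h)\to0$ as $h\to1$ in
$H$. Thus $d\psi$ tends to $0$ at the identity. Since $\pi$ is open, so does $d\varphi$.

(ii). The centre $Z$ of $H$ is finitely generated, so $\Hom(Z,\RR)$ is finite-dimensional. It suffices to show that
$\varphi$ is a homomorphism whenever $\psi$ vanishes on $Z$. In that case $\psi$ descends to $H/Z$ by
Lemma~\ref{lem:normal}. Let $H/Z=K_0A_0N_0$ be an Iwasawa decomposition. Being bounded near the identity, $\psi$ is
bounded on the compact group $K_0$. It is a homomorphism on $A_0N_0$, hence vanishes on $N_0$. It vanishes on $A_0$ by
invariance under the Weyl group. Thus $\psi$ is bounded, hence zero, on $H$. It follows that $d\psi=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qm}]
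Fix $g\in G$ and $n\geq1$. For $u\in G$ we have
$$(gu)^n=g^nw,\qquad\text{where }w=(g^{-(n-1)}ug^{n-1})\cdots(g\inv ug)\,u.$$
As $u\to1$, each of the $n$ factors of $w$ tends to $1$, and $\varphi$ takes the value $\varphi(u)$ on each. By
Proposition~\ref{prop:qm:local}(i) we have $\varphi(w)-n\varphi(u)\to0$. Since
$|n\varphi(gu)-n\varphi(g)-\varphi(w)|\leq\Delta$, we obtain $\limsup_{u\to1}|d\varphi(g,u)|\leq\Delta/n$. As $n$ is
arbitrary,
\begin{equation}\label{eq:local}
\varphi(gu)=\varphi(g)+\varphi(u)+o(1)\qquad\text{as }u\to1.
\end{equation}
Now fix $g,h\in G$ and let $u,v\to1$. By \eqref{eq:local} and Proposition~\ref{prop:qm:local}(i),
$$\varphi(gu\cdot hv)=\varphi(gh)+\varphi(h\inv uh\cdot v)+o(1)=\varphi(gh)+\varphi(u)+\varphi(v)+o(1).$$
Subtracting the expansions \eqref{eq:local} of $\varphi(gu)$ and $\varphi(hv)$ gives $d\varphi(gu,hv)\to d\varphi(g,h)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:qm}]
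(i). Let $m$ be a left invariant mean on the bounded continuous functions on $G$. By Theorem~\ref{thm:qm} we may define a
bounded function $b$ by $b(g)=m(d\varphi(g,\cdot))$. Averaging the identity
$$d\varphi(g,h)+d\varphi(gh,k)=d\varphi(g,hk)+d\varphi(h,k)$$
over $k$ shows that $\varphi+b$ is a homomorphism. Then $b$ is homogeneous and bounded, hence zero. The assertion on
the stable commutator length follows from Bavard duality \cite{Bavard}.

(ii). The Davis realization of the building is simply connected, and a chamber is a strict fundamental domain for $G$.
Hence $G$ is the direct limit of the stabilizers of the spherical residues containing this chamber
\cite[Corollary~II.12.21]{BH}. These stabilizers are compact and open. By Proposition~\ref{prop:qm:compact}, the
restrictions of $\varphi$ to them are homomorphisms. They are compatible, and so extend to a homomorphism
$\chi:G\to\RR$. The quasi-morphism $\varphi-\chi$ vanishes near the identity, and is thus continuous by \eqref{eq:local}.
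\end{proof}

\subsection{Actions on hyperbolic spaces}\label{sec:hyp}

Let a group $G$ act by isometries on a $\delta$-hyperbolic geodesic space $Y$ with base point $o$. Two loxodromic
elements are \textbf{independent} if they have no common fixed point in $\bd Y$. Two loxodromic elements $g,h$ are
\textbf{$G$-equivalent} if there is $B>0$ such that for every $n\geq1$ there exist $\gamma\in G$ and integers $a<b$ with
$$d(\gamma g^{-n}.o,h^a.o)\leq B\qquad\text{and}\qquad d(\gamma g^n.o,h^b.o)\leq B.$$
This is an equivalence relation. By \cite[Theorem~1]{BF}, if $G$ contains two independent loxodromic elements which are
not $G$-equivalent, then $\QH(G)$ is infinite-dimensional. (That theorem is stated for graphs. It applies to the graph on
the set $Y$ in which points at distance at most $1$ are adjacent.)

We also use the classification of actions on hyperbolic spaces, see \cite[Section~3]{CCMT}. A group with unbounded orbits
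has a non-empty limit set. If moreover it has no finite orbit in $\bd Y$, then its limit set $\Lambda$ is perfect, and the
pairs of fixed points of its loxodromic elements are dense in $\Lambda\times\Lambda$ \cite[Chapter~7]{DSU}.

\begin{proof}[Proof of Theorem~\ref{thm:hyp}]
We show that the open subgroup $O$ has bounded orbits. Suppose not. Since $O$ is commensurated, its limit set $\Lambda$
is non-empty, closed and $G$-invariant. It therefore contains the fixed points of all loxodromic elements of $G$, and is
infinite. A group fixing two points of $\bd Y$ has at most two limit points, so at most one point of $\bd Y$ has a finite
$O$-orbit. Such a point would be fixed by $G$. Hence $O$ has no finite orbit in $\bd Y$.

By Proposition~\ref{prop:qm:local}(ii) and \cite[Theorem~1]{BF}, any two independent loxodromic elements of $O$ are
$O$-equivalent. Fix a loxodromic element $h\in O$. We claim that every loxodromic $g\in G$ is $G$-equivalent to $h$.
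This contradicts the hypothesis.

Let $k\geq1$. Choose a loxodromic element $f\in O$, independent of $h$, whose repelling and attracting points are very
close to those of $g$. Then for all large $n$ a geodesic $[f^{-n}.o,f^n.o]$ passes within distance $C_0$ of $g^{-k}.o$ and
of $g^k.o$, in this order, where $C_0$ depends only on $g$ and $\delta$. Since $f$ is equivalent to $h$, there are
$\gamma\in O$ and $a<b$ such that the endpoints of $\gamma.[f^{-n}.o,f^n.o]$ are within distance $B$ of those of
$[h^a.o,h^b.o]$, where $B$ does not depend on $n$. Away from the $(B+2\delta)$-neighbourhoods of its endpoints, the first
geodesic lies within $2\delta$ of the second. Taking $n$ large, we deduce that $[h^a.o,h^b.o]$ passes within
$C_0+2\delta$ of $\gamma g^{-k}.o$ and $\gamma g^k.o$, in this order up to an error depending only on $\delta$.
Finally, $[h^a.o,h^b.o]$ stays at a bounded distance from the orbit $\langle h\rangle.o$, with a bound depending only on
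$h$ and $\delta$. None of these last constants depends on $k$, and the claim follows.
\end{proof}

\appendix
\section{Two discontinuous quasi-morphisms}

The first example shows that the conclusion of Theorem~\ref{thm:qm} cannot be replaced by that of
Corollary~\ref{cor:qm}(ii), even for connected Lie groups.

\begin{example}\label{ex:central}
Let $H$ be the universal cover of $\PSL_2(\RR)$, let $\tau:H\to\RR$ be the translation number, and let $z$ be the
generator of the centre with $\tau(z)=1$. Choose $\alpha\in\RR/\ZZ$ of infinite order and an abstract homomorphism
$\chi:\RR/\ZZ\to\RR$ with $\chi(\alpha)=1$. The map $(h,t)\mapsto\tau(h)+\chi(t)$ descends to a homogeneous
quasi-morphism $\varphi$ of the Lie group
$$G=(H\times\RR/\ZZ)/\langle(z,-\alpha)\rangle .$$
Let $g$ be the image of $(z,0)$, so that $\varphi(g)=1$. Every homomorphism $G\to\RR$ vanishes on $g$ because $H$ is
perfect. Every continuous homogeneous quasi-morphism vanishes on $g$ because $g$ lies in the compact image of
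$\RR/\ZZ$. Hence $\varphi$ is not a sum of two such maps.
\end{example}

The second shows that local compactness cannot be replaced by completeness.

\begin{example}\label{ex:Polish}
Let $F$ be a discrete free group of rank two, and let $\varphi_0$ be a homogeneous quasi-morphism of $F$ with
$d\varphi_0(a,b)\neq0$ for some $a,b\in F$. Let $\omega:\RR^\NN\to\RR$ be a linear map whose restriction to bounded
sequences is the limit along a non-principal ultrafilter. The formula $\varphi((g_n))=\omega((\varphi_0(g_n)))$ defines a
homogeneous quasi-morphism of the Polish group $F^\NN$. Let $a_k$ (respectively $b_k$) be the sequence whose first $k$
terms are $1$ and whose other terms are $a$ (respectively $b$). Then $a_k$ and $b_k$ tend to the identity, while
$d\varphi(a_k,b_k)=d\varphi_0(a,b)$ for all $k$. Hence $d\varphi$ is not continuous.
\end{example}

\end{document}
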